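\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathsf D}
\newcommand{\nn}{\mathbf n}
\newcommand{\TT}{\mathbf T}
\newcommand{\tu}{\tilde u}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Universality of the mesoscopic limit of two-periodic\\ domino tilings in arbitrary domains}
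\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider domino tilings of a region of linear size $n$ and arbitrary shape, with two-periodic weights $1$ and $a=1-Bn^{-1/2}$. For the Aztec diamond, Bain found a new scaling limit in a window of size $n^{1/2}$ at the center, where an ordered region is being born. We prove that this limit is universal. It appears at every nondegenerate critical point of the limit shape, whatever the boundary conditions, and it depends only on $B$ and on the Hessian at that point. We obtain the inverse Kasteleyn matrix throughout the window, all dimer correlations, and convergence in law of the height function. The only hypothesis is convergence of the height function to its limit shape, with no rate. No formula for the inverse Kasteleyn matrix of the region is used.
\end{abstract}

\section{Introduction}

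\subsection{Overview}

In a \textit{dimer model} one draws a perfect matching of a weighted graph, each matching being weighted by the product of its edge weights. On the square grid this is a random \textit{domino tiling}. All correlations are minors of the inverse of the \textit{Kasteleyn matrix} \cite{Kas,Ken97}. On large regions the \textit{height function} of the tiling concentrates near a \textit{limit shape} \cite{CKP}. Periodic weights allow frozen, disordered and ordered (gas) phases \cite{KOS}.

Much of our knowledge of how these phases meet comes from the two-periodic Aztec diamond, whose inverse Kasteleyn matrix is known exactly \cite{CY,CJ,DK}. For fixed weights $1$ and $a<1$ there is an ordered region in the middle, with Airy fluctuations along its boundary \cite{BCJ,CDF}. Bain \cite{Bain} let $1-a$ be of order $n^{-1/2}$, so that the ordered region is only as wide as the correlation length. Along a diagonal she expressed the local correlations through new double contour integrals; two-point functions were then studied numerically in \cite{Bain2}. A similar \textit{mesoscopic limit} had been seen in simulations of the six-vertex model \cite{BR}, and \cite{Bain} anticipates it in other models. This raises the question whether the limit belongs to the Aztec diamond or to the birth of an ordered region in general.

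Earlier work does not decide this. Near-critical dimers have been analyzed in the whole plane \cite{Chh,Mas} and in Temperleyan domains \cite{BHS,BMR}, where the height function is related to the sine-Gordon field. There the limit shape is flat, while here its curvature creates the new limit. For curved limit shapes, exact formulas are available on special families of graphs, such as those of \cite{BBG}. For uniform lozenge tilings, Aggarwal \cite{Agg} identified the local statistics in general domains and Huang \cite{Hua} the height fluctuations in polygons. Those models have no ordered phase. Moreover, the mesoscopic limit is a correction of order $n^{-1/2}$ to the local statistics, so convergence to a local Gibbs measure cannot detect it.

\subsection{Informal description of our results}

Take any sequence of regions whose limit shape has a point with zero slope and nonzero Hessian. Such a point is a saddle. At distance $r$ from it the slope is of order $r/n$, and this competes with the inverse correlation length $1-a$ when $r$ is of order $n^{1/2}$. We show that on this scale the inverse Kasteleyn matrix is that of the ordered phase plus $n^{-1/2}$ times an explicit double integral. The region enters the integral only through the Hessian. The same is then true of the dimer correlations and of the limiting height field.

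In fact we approximate the inverse Kasteleyn matrix up to distance $n^\beta$ from the saddle, with error $n^{-\beta}$ in the natural gauge, for every $\beta<2/3$. This range covers the crossover from the ordered region into the disordered phase around it.

The difficulty is that the limit shape determines the height only up to $o(n)$, while we need precision $o(1)$. We gain this precision in three stages. A switching inequality for monomers and the variational principle bound the inverse Kasteleyn matrix up to a factor $e^{o(n)}$. An iteration over scales reduces this factor to a power of $n$. Finally, the fact that variances are nonnegative removes the power.

Several of the tools have precedents. Switching along alternating paths is classical \cite{HL}; see \cite{GCI} for recent dimer inequalities of a related kind. The iteration is modeled on improvement of flatness for elliptic equations \cite{Sav}, and it uses relaxed limits as in \cite{BP}. Our local inverse has the shape of the formulas in \cite{CJ,Bain}. Local double integrals also serve as approximate inverses in \cite{Hua}, where they are patched together over the whole polygon.

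\section{Main result}

\subsection{Definition of model}

We identify $\R^2$ with $\C$ and write $\D(x,r)$ for the disc with center $x$ and radius $r$. A vertex $x=(x_1,x_2)\in\Z^2$ is \textit{black} if $x_1+x_2$ is even and \textit{white} otherwise. The letters $b$ and $w$ denote black and white vertices. Put $\eps(x)=(-1)^{x_2}$. Fix $B>0$ and let
\[
a=1-Bn^{-1/2}.
\]
The edge from $x$ to $x+e_j$, where $e_1,e_2$ are the unit vectors, has weight $a$ if $x_j$ is even and weight $1$ otherwise.

Let $\Omega_n\subset\Z^2$ be the graph dual to a finite simply connected region that can be tiled by dominos. Let $\omega$ be a random perfect matching of $\Omega_n$, with probability proportional to the product $\mathrm{wt}(\omega)$ of its weights. Its height function $h_n$ is defined on faces, up to a constant. It increases by $1_{e\in\omega}-1/4$ when we cross an edge $e$ with its white endpoint on our left.

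\begin{assumption}\label{ass}
For some $\delta_0>0$, the graph $\Omega_n$ contains all vertices of $\D(0,\delta_0n)$. On $\D(0,\delta_0)$ the functions $n^{-1}h_n(n\,\cdot)$ converge uniformly in probability, modulo constants, to a $C^2$ function $h$ with $\nabla h(0)=0$ and $D^2h(0)\neq0$.
\end{assumption}

The assumption is in force from now on. It implies $\Delta h(0)=0$ (see Section~\ref{sec:macro}), so the Hessian is encoded by the nonzero complex number
\begin{equation}\label{eq:Lambda}
\Lambda=-\pi\big(\partial_1\partial_2h(0)+i\,\partial_1^2h(0)\big).
\end{equation}

\begin{remark}
Suppose that the regions, scaled by $1/n$, and their boundary heights converge as in \cite[Theorem 1.1]{CKP}. Under the uniform measure, a macroscopic deviation from the limit shape has probability at most $e^{-cn^2}$ \cite{CKP}. Our weights change probabilities by a factor $e^{O(n^{3/2})}$, so the limit shape is unchanged. It is analytic wherever it is $C^1$ with non-extremal slope; see \cite{DS} for the $C^1$ regularity. Hence Assumption~\ref{ass} holds, after a translation, at every nondegenerate critical point of the limit shape of \emph{uniform} domino tilings.
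\end{remark}

\subsection{Kasteleyn solution}

For an edge $e=(w,b)$ let $K_e=K(b,w)$ be its weight times the complex unit $w-b$. Set $K(b,w)=0$ for other pairs. The restriction of $K$ to $\Omega_n$ is a Kasteleyn matrix, and we write $F=K_{\Omega_n}^{-1}$ for its inverse. By \cite{Ken97}, distinct edges $e_j=(w_j,b_j)$ satisfy
\begin{equation}\label{eq:det}
\mathbb P(e_1,\dots,e_k\in\omega)=\det\big(K_{e_i}F(w_i,b_j)\big)_{i,j\le k}.
\end{equation}
On all of $\Z^2$ the matrix $K$ has a unique bounded inverse $\KK^{-1}$, which is the kernel of the ordered phase.

\subsection{Main theorem}

For $u\in\C\setminus\{0\}$ and $\eps=\pm1$ let
\[
S_z(u)=\frac{uz}2+\frac{B^2\bar z}{4u}-\frac{u^2}{8\Lambda}-\frac{B^4}{32\bar\Lambda u^2},
\qquad p^\pm_\eps(u)=1+\eps\,\frac{B(1\pm i)}{2u}.
\]
Define
\begin{equation}\label{eq:W}
\mathcal W_{\eps,\eps'}(z,\zeta)=\frac1{8\pi^2i}\int_{\sqrt\Lambda\,\R}du\int_{i\sqrt\Lambda\,\R}dv\;
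\frac{p^+_\eps(u)\,p^-_{\eps'}(v)}{u-v}\,e^{S_z(u)-S_\zeta(v)} .
\end{equation}
Both lines are oriented by the real parameter, with the same choice of $\sqrt\Lambda$. The integrand decays rapidly at $0$ and at $\infty$.

\begin{theorem}\label{thm:main}
There are points $x_n\in\C$ with $x_n=o(n)$ such that
\[
K_{\Omega_n}^{-1}(w,b)=\KK^{-1}(w,b)+n^{-1/2}\,
\mathcal W_{\eps(w),\eps(b)}\Big(\frac{w-x_n}{\sqrt n},\frac{b-x_n}{\sqrt n}\Big)+o(n^{-1/2}),
\]
uniformly for $w,b\in\D(x_n,\rho\sqrt n)$, for every fixed $\rho$.
\end{theorem}

The proof is in Section~\ref{sec:proofmain}. Some recentering is necessary, since Assumption~\ref{ass} locates the saddle only up to $o(n)$. For $z\ne\zeta$ put
\[
\mathcal K_{\eps,\eps'}(z,\zeta)=\mathcal W_{\eps,\eps'}(z,\zeta)
+\frac1{4\pi}\int_\infty^0p^+_\eps(u)p^-_{\eps'}(u)\,
e^{u(z-\zeta)/2+B^2(\bar z-\bar\zeta)/(4u)}\,du,
\]
where the integral is along a ray on which $\Re(u(z-\zeta))<0$.

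\begin{corollary}\label{cor:edges}
Let $e_j=(w_j,b_j)$, $1\le j\le k$, be edges such that $(b_j-x_n)/\sqrt n\to z_j$ and such that $w_j-b_j$ and $\eps(b_j)$ are fixed. Then
\[
\mathbb P(e_1\in\omega)=K_{e_1}\KK^{-1}(w_1,b_1)+n^{-1/2}(w_1-b_1)\mathcal W_{\eps(w_1),\eps(b_1)}(z_1,z_1)+o(n^{-1/2}).
\]
If the $z_j$ are distinct, then
\[
n^{k/2}\,\mathbb E\prod_{j=1}^k\big(1_{e_j\in\omega}-\mathbb P(e_j\in\omega)\big)\longrightarrow
\det\big(1_{i\neq j}\,(w_i-b_i)\,\mathcal K_{\eps(w_i),\eps(b_j)}(z_i,z_j)\big)_{i,j\le k}.
\]
\end{corollary}

For a real $\psi\in C_c^\infty(\C)$ with integral zero, let
\[
h_n(\psi)=\sum_{f}\big(h_n(f)-\mathbb Eh_n(f)\big)\int_{(f-x_n)/\sqrt n}\psi ,
\]
where the sum is over faces $f$, viewed as unit squares.

\begin{corollary}\label{cor:height}
The variables $h_n(\psi)$ converge jointly in law and in moments. The law of the limit depends only on $B$ and $\Lambda$.
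\end{corollary}

\begin{remark}
For the Aztec diamond of order $n$, the arctangent law \cite{CEP} gives $\Lambda=\pm i$. Each contour in \eqref{eq:W} consists of two half-lines, and the four resulting integrals play the role of the four double integrals in \cite{Bain}. For real $z$, critical points of $S_z$ coalesce at $|z|=B/(2\sqrt2)$. In the coordinates of \cite{Bain} this is the threshold $\alpha=-1/\sqrt2$.
\end{remark}

\begin{remark}
We do not treat degenerate critical points, the case $(1-a)\sqrt n\to\infty$, or the six-vertex model away from the free fermion point.
\end{remark}

\subsection{Overview of paper}

Section~\ref{sec:results} constructs an explicit local inverse of $K$, states four asymptotic results, and deduces Theorem~\ref{thm:main} and its corollaries. Sections~\ref{sec:monomers}, \ref{sec:poly} and \ref{sec:sharp} carry out the three stages described above. The contour estimates are in Appendix~\ref{sec:appendix}. Throughout, $n$ is large and $C,c$ denote positive constants independent of $n$.

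\section{Main asymptotic results and proof of main theorem}\label{sec:results}

\subsection{Plane waves and a local inverse}

For $k\in\C^2$ put $s_j=\sinh k_j$ and
\[
u=s_1-is_2,\qquad \tu=s_1+is_2,\qquad \tau_\pm=\frac{1-a}{1+a}(\cosh k_1\pm i\cosh k_2),\qquad \mu^2=\frac{(1-a)^2}{2a}.
\]
Direct substitution shows that $K$ maps the function $e^{k\cdot w}(f_++\eps(w)f_-)$ to
\[
(1+a)\,e^{k\cdot b}\big[(\tu f_+-\tau_-f_-)+\eps(b)(uf_--\tau_+f_+)\big].
\]
This linear map of $(f_+,f_-)$ has determinant $(1+a)^2(u\tu-\tau_+\tau_-)=4a(u\tu-\mu^2)$. Fourier inversion therefore gives, with $k=i\theta$,
\begin{equation}\label{eq:fourier}
\KK^{-1}(w,b)=\frac{1+a}{8\pi^2a}\int_{[-\pi/2,\pi/2]^2}e^{k\cdot(w-b)}\,
\frac{u+\eps(w)\tau_++\eps(b)\tau_-+\eps(w)\eps(b)\tu}{u\tu-\mu^2}\,d\theta .
\end{equation}

We parametrize part of the curve $u\tu=\mu^2$ by the annulus
\[
\A=\{\mu^2/c_0\le|u|\le c_0\},\qquad c_0=1/100 .
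\]
For $u\in\A$ set $\tu=\mu^2/u$ and $k_j=\operatorname{arcsinh}s_j$. Then $\tau_+\tau_-=\mu^2$, and
\begin{equation}\label{eq:ks}
s\cdot x=\tfrac12(ux+\tu\bar x),\qquad |k_j-s_j|\le\max(|u|,|\tu|)^3 .
\end{equation}
The plane waves
\[
\phi_u(w)=e^{k\cdot w}\big(1+\eps(w)\tau_+/u\big),\qquad
\phi^*_u(b)=e^{-k\cdot b}\big(1+\eps(b)\tau_-/u\big)
\]
satisfy $K\phi_u=0$ and $\phi^*_uK=0$. With $\kappa=(1+a)/(8\pi a)$ we have
\begin{equation}\label{eq:ray}
\KK^{-1}(w,b)=\kappa\int_\ell\frac{\phi_u(w)\phi_u^*(b)\,du}{\cosh k_1\cosh k_2}+O(e^{-c|w-b|}).
\end{equation}
Here $\ell$ is the part in $\A$ of a coordinate half-axis on which $\Re(u(w-b))\le-|u||w-b|/\sqrt2$. It is oriented towards $0$.

To see this, suppose that $w_1-b_1\ge|w_2-b_2|$; the other three cases are analogous. The integrand of \eqref{eq:fourier} is $\pi$-periodic in $\theta_1$. Moving $k_1$ to the left picks up one pole, at $s_1=-(\mu^2+\sin^2\theta_2)^{1/2}$. As $\theta_2$ increases, $u=s_1+\sin\theta_2$ moves inwards along the negative axis, and $d\theta_2/s_1=du/(u\cosh k_2)$. The numerator factors as $u(1+\eps(w)\tau_+/u)(1+\eps(b)\tau_-/u)$. The part of the path outside $\A$ has $|s_1|\ge c_0/2$ and gives the error term.

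Call a function $Q=\Re G$ \textit{admissible} if
\[
G(x)=\tfrac12\lambda(x-x_*)^2,\qquad x_*\in\C,\qquad |\Lambda|/2\le n|\lambda|\le2|\Lambda| .
\]
We call $x_*$ its \textit{center}. Let $V(u)=u^2/(8\lambda)+\tu^2/(8\bar\lambda)$, $\Gamma=\A\cap\sqrt\lambda\,\R$ and $\Gamma'=\A\cap i\sqrt\lambda\,\R$. Define
\begin{equation}\label{eq:P}
P_Q(w,b)=\KK^{-1}(w,b)+\frac{\kappa}{2\pi i}\int_\Gamma du\int_{\Gamma'}dv\;
\frac{\phi_u(w)e^{-k(u)\cdot x_*-V(u)}\;\phi^*_v(b)e^{k(v)\cdot x_*+V(v)}}{(u-v)\cosh k_1(v)\cosh k_2(v)} .
\end{equation}
Since the second term is a superposition of plane waves, $KP_Q=P_QK=I$ exactly.

The remainder $R=F-P_Q$ thus satisfies $KR=0$ and $RK=0$ in the interior of $\Omega_n$. If $\chi,\chi'$ are cutoff functions supported there, then $K\chi R=[K,\chi]R$ and $R\chi'K=R[\chi',K]$. This gives the reproducing formula
\begin{equation}\label{eq:reproduce}
\chi R\chi'=P_Q\,[K,\chi]\,R\,[\chi',K]\,P_Q .
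\end{equation}

\subsection{Statement of asymptotic results}

The first result concerns only the explicit kernel. It is proved in Appendix~\ref{sec:appendix}.

\begin{theorem}\label{thm:P}
There are $c_*,C>0$ such that the following holds for admissible $Q$ and $\sqrt n\le r\le c_*n$.
\begin{enumerate}
\item[(a)] For $w,b\in\D(x_*,r)$,
\[
|P_Q(w,b)|\le C|w-b|^{-1}\exp\big(Q(w)-Q(b)+Cr^4/n^3\big).
\]
\item[(b)] Suppose that $r/\sqrt n\to\infty$, $r^4/n^3\to0$ and $n\lambda\to\Lambda$. Let $z=(w-x_*)/r$ and $\zeta=(b-x_*)/r$ stay in a compact set on which $z$, $\zeta$ and $z-\zeta$ do not vanish. Then, uniformly,
\[
re^{-Q(w)+Q(b)}P_Q(w,b)=X+\eps(w)\eps(b)\bar X+o(1),
\]
where
\[
X=\frac{e^{i\Im(G(w)-G(b))}A(z)}{2\pi A(\zeta)(z-\zeta)},\qquad A(z)=\exp\Big(\frac{B^2\bar z}{8\Lambda z}\Big).
\]
\item[(c)] Let $b_0\in\D(x_*,r)$ with $|b_0-x_*|/\sqrt n\to\infty$. There is a function $q$ on black vertices with $qK=0$, $q(b_0)=1$ and
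\[
|q(b)|\le C\exp\big(Q(b_0)-Q(b)+Cr^4/n^3\big)\quad\text{on }\D(x_*,r).
\]
The same holds for white vertices, with $Kq=0$ and with $-Q$ in place of $Q$.
\end{enumerate}
\end{theorem}

The next three results are successively stronger bounds on $F$. They are proved in Sections~\ref{sec:monomers}, \ref{sec:poly} and \ref{sec:sharp}.

\begin{theorem}\label{thm:macro}
There are $\delta_1>0$ and a function $\gamma(z)=\frac12\Re(\Lambda z^2)+o(|z|^2)$ such that, uniformly for $w,b\in\D(0,\delta_1n)$,
\[
\log|F(w,b)|\le n\gamma(w/n)-n\gamma(b/n)+o(n).
\]
\end{theorem}

\begin{theorem}\label{thm:poly}
For each $\beta'\in(1/2,2/3)$ there are admissible $Q_n$, with centers $x_n=o(n)$ and coefficients $\lambda_n$ satisfying $n\lambda_n\to\Lambda$, such that
\[
|F(w,b)|\le n^Ce^{Q_n(w)-Q_n(b)}\quad\text{for }w,b\in\D(x_n,n^{\beta'}).
\]
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $1/2<\beta<\beta'<2/3$ and let $Q_n$ be as in Theorem~\ref{thm:poly}. Then
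\[
|F(w,b)-P_{Q_n}(w,b)|\le n^{-\beta}e^{Q_n(w)-Q_n(b)}\quad\text{for }w,b\in\D(x_n,n^{\beta}).
\]
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

Apply Theorem~\ref{thm:sharp} with $\beta=3/5$. Since $Q_n$ is bounded on $\D(x_n,\rho\sqrt n)$, we have $F=P_{Q_n}+o(n^{-1/2})$ there. In \eqref{eq:P} replace $u,v$ by $u/\sqrt n,v/\sqrt n$. We have
\[
n\mu^2\to B^2/2,\qquad \sqrt n\,\tau_\pm\to B(1\pm i)/2,\qquad \kappa\to1/(4\pi).
\]
By \eqref{eq:ks}, $\sqrt n$ times the integrand converges to that of \eqref{eq:W}. In the new variables $\Re V(u)\ge c(|u|^2+|u|^{-2})$ on $\Gamma$ and $|k\cdot(w-x_n)|\le C(|u|+|u|^{-1})$. The same bounds hold for $-V(v)$ and $k\cdot(b-x_n)$ on $\Gamma'$, and $|u-v|\ge|u|$. Dominated convergence finishes the proof.\qed

\subsection{Proof of Corollaries \ref{cor:edges} and \ref{cor:height}}

The same substitution in \eqref{eq:ray} shows that $\sqrt n\,F\to\mathcal K$, locally uniformly off the diagonal. Also $|F(w,b)|\le C/|w-b|$ in the window, by Theorems~\ref{thm:P}(a) and \ref{thm:sharp}. Let $L(e,e')=K_eF(w_e,b_{e'})$. By \eqref{eq:det}, the centered moment of distinct edges is the minor of $L$ with its diagonal set to zero. This gives Corollary~\ref{cor:edges}.

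For Corollary~\ref{cor:height}, linearity reduces us to a single $\psi$. Write $\psi$ as the divergence of a smooth compactly supported vector field and sum by parts. This gives
\[
h_n(\psi)=\sum_e\varphi_e\big(1_{e\in\omega}-\mathbb P(e\in\omega)\big).
\]
The sum has $O(n)$ terms. On each of the finitely many translation classes of edges, $\sqrt n\,\varphi_e$ converges uniformly to a continuous function of the rescaled position.

For $k\ge2$, the $k$th cumulant is a combination of the traces $\tr(\varphi^{j_1}L\cdots\varphi^{j_l}L)$ with $j_1+\dots+j_l=k$ and all $j_i\geq1$ \cite{Sos}. The coefficient for $l=k$ is $(-1)^{k-1}(k-1)!$. Let $k\ge3$. The terms with $l<k$ are $O(n^{-1/2}\log n)$. The term with $l=k$ converges, by dominated convergence, to a cyclic integral of $\mathcal K$. This integral is at most $C^k$, because the kernel $|z-\zeta|^{-1}$ on a bounded set belongs to the Schatten class of order $3$.

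For the variance we argue as in \cite{Ken01}. Take faces $f_0,f_1$ at fixed distinct rescaled positions outside the support of $\psi$. Since $\int\psi=0$, the variance is a double Riemann sum of
\[
\operatorname{Cov}\big(h_n(f)-h_n(f_0),\,h_n(f')-h_n(f_1)\big).
\]
Expand this covariance along disjoint dual paths that leave $f$ and $f'$ in opposite directions. It is at most $C+C\log\big(1+\sqrt n/(1+|f-f'|)\big)$ in absolute value. For distinct rescaled positions and fixed parities of the faces, it converges to an integral of $\mathcal K$. So the variance converges too.

The limiting cumulants depend only on $B$, $\Lambda$ and $\psi$. They are bounded by $k!\,C^k$, so they determine the limiting law.\qed

\section{Monomer correlations}\label{sec:monomers}

For a set $S$ of vertices let $Z(S)$ be the partition function of $\Omega_n\setminus S$. Put $Z=Z(\emptyset)$ and $M(w,b)=Z(\{w,b\})/Z$. The cofactor formula gives $|F|\le M$. If $w$ and $b$ are adjacent, then $M(w,b)\le1/a$.

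\subsection{Two switching inequalities}

\begin{lemma}\label{lem:switch}
\textup{(a)} If $w'$ and $b'$ are adjacent, then $a\,M(w',b)\,M(w,b')\le M(w,b)$ for all $w,b$.

\textup{(b)} For distinct $w_1,\dots,w_k,b_1,\dots,b_k$,
\[
Z(\{w_1,\dots,w_k,b_1,\dots,b_k\})\le Z\sum_{\pi\in S_k}\prod_jM(w_j,b_{\pi(j)}).
\]
\end{lemma}

\begin{proof}
(a) The cases $w=w'$ and $b=b'$ are trivial. Otherwise superimpose a matching of $\Omega_n\setminus\{w',b\}$, a matching of $\Omega_n\setminus\{w,b'\}$ and the edge $w'b'$. The result consists of a path from $w$ to $b$, some double edges and some number $l$ of longer cycles. It arises from at most $2^l$ pairs of matchings. It also splits in exactly $2^l$ ways into a matching of $\Omega_n$ and a matching of $\Omega_n\setminus\{w,b\}$. Since the edge $w'b'$ has weight at least $a$, the claim follows.

(b) Let $S$ be the set of the $2k$ vertices. Superimpose a matching of $\Omega_n\setminus S$ and a matching of $\Omega_n$. The alternating path from $w_1$ ends at some $b_j$. Exchanging the two matchings along this path is injective and preserves the product of weights. Hence $Z(S)Z\le\sum_jZ(\{w_1,b_j\})Z(S\setminus\{w_1,b_j\})$, and we conclude by induction.
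\end{proof}

\subsection{A lower bound}

\begin{lemma}\label{lem:lower}
There is $\delta_1>0$ such that $\log M(w,b)\ge-C|w-b|-o(n)$, uniformly on $\D(0,\delta_1n)$.
\end{lemma}

\begin{proof}
Let $\eta>0$ be a small absolute constant. By Assumption~\ref{ass} there are $\delta_2>0$ and $\ell_n\to\infty$ with $\ell_n=o(n)$ such that, with probability at least $1/2$,
\begin{equation}\label{eq:flat}
|h_n(f)-h_n(f')|\le\eta(|f-f'|+\ell_n)\quad\text{for all faces in }\D(0,\delta_2n).
\end{equation}
Fix such an $\omega$. Orient its edges from black to white and all other edges from white to black. Let $j_e=3/4$ on $\omega$ and $j_e=1/4$ elsewhere. This flow is divergence free, and up to a global sign it is the dual gradient of $h_n$. Put $L=|w-b|+\ell_n$. We claim that there is a directed path from $b$ to $w$ of length at most $CL$.

Let $d(x)$ be the directed distance from $b$, and let $\Phi=\min(d,C_1L)$ with $C_1$ to be chosen. We take $\delta_1$ so small that all vertices considered below lie in $\D(0,\delta_2n)$. The increment $\nabla_e\Phi$ along a directed edge is at most $1$, and it vanishes far from $b$. Let $\chi(x)=(1+|x-b|/L)^{-4}$, evaluated at midpoints of edges and faces. Let $f_0$ be a face next to $b$. Summation by parts gives
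\[
\sum_ej_e\chi(e)\nabla_e\Phi=\pm\sum_f\big(h_n(f)-h_n(f_0)\big)\sum_{e\in\partial f}\big(\chi(e)-\chi(f)\big)\nabla_e\Phi ,
\]
where the edges in the inner sum are traversed counterclockwise. We have $|\chi(e)-\chi(f)|\le C\chi(e)/(L+|f-b|)$. So by \eqref{eq:flat} the right side is at most $C\eta\sum_e\chi(e)|\nabla_e\Phi|$ in absolute value. Since $|\nabla_e\Phi|\le2-\nabla_e\Phi$ on directed edges, for small $\eta$ we obtain
\begin{equation}\label{eq:BV}
\sum_e\chi(e)|\nabla_e\Phi|\le C\sum_e\chi(e)\le CL^2 .
\end{equation}
The constants do not depend on $C_1$.

As $j$ is divergence free, at least a quarter of the boundary edges of $S_t=\{d\le t\}$ point outwards. The isoperimetric inequality gives $|S_{t+1}|\ge|S_t|+\frac13|S_t|^{1/2}$, so $|S_L|\ge cL^2$. Let $\mathcal B$ be the square of side $6L$ centered at $b$. By \eqref{eq:BV} and the $\ell^1$ Poincar\'e inequality, the mean deviation of $\Phi$ from its average on $\mathcal B$ is at most $CL$. Since $\Phi\le L$ on $S_L\subset\mathcal B$, it follows that $\Phi\le C_2L$ on more than half of $\mathcal B$, with $C_2$ independent of $C_1$. Choose $C_1>C_2$. Then more than half of $\mathcal B$ can be reached from $b$ in $C_2L$ steps. With all arrows reversed, the same argument shows that $w$ can be reached in $CL$ steps from more than half of $\mathcal B$. The claim follows.

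A simple directed path from $b$ to $w$ is alternating, and it begins and ends with edges of $\omega$. Switching along it gives a matching of $\Omega_n\setminus\{w,b\}$. The weight changes by a factor at least $a^{CL}$, and each image has at most $4^{CL}$ preimages. Hence $M(w,b)\ge e^{-CL}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:macro}}\label{sec:macro}

We use the following form of \cite[Theorems 1.1 and 4.3]{CKP}. Let $\Sigma$ be a square. A \textit{pattern} is a set of disjoint edges, each with an endpoint in $n\Sigma$, that covers all vertices of $n\Sigma$. Let $h'$ be a $C^1$ function on $\Sigma$ with small gradient. Then the number of patterns whose height function is within $\delta n$ of $nh'(\cdot/n)$, modulo constants, is
\begin{equation}\label{eq:CKP}
\exp\Big(n^2\int_\Sigma\ent(\nabla h')+o(n^2)\Big)
\end{equation}
if $\delta\to0$ slowly enough. The sum over the $e^{O(n)}$ boundary conditions does not affect this estimate. The entropy $\ent$ is analytic near $0$. Expanding the formula in \cite[Section 1.1]{CKP}, with our heights and per unit area, gives
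\begin{equation}\label{eq:ent}
\ent(t)=\ent(0)-\tfrac\pi2|t|^2+O(|t|^3).
\end{equation}

Fix a black vertex $b_0$ next to the origin and let $g(w)=\log M(w,b_0)$. This is finite on $\D(0,\delta_1n)$ by Lemma~\ref{lem:lower}. If $w'$ is adjacent to $b$, Lemma~\ref{lem:switch}(a) gives
\[
\log M(w,b)\le g(w)-g(w')+C .
\]
Together with Lemma~\ref{lem:lower}, this yields $|g(w)-g(w')|\le C|w-w'|+o(n)$ for all $w,w'$. So every subsequence has a further subsequence along which $g=\varphi+\mathrm{const}+o(n)$, where $\varphi(x)=n\gamma(x/n)$ and $\gamma$ is Lipschitz with $\gamma(0)=0$. Along it,
\begin{equation}\label{eq:Mgauge}
\log|F(w,b)|\le\log M(w,b)\le\varphi(w)-\varphi(b)+o(n).
\end{equation}
It remains to identify $\gamma$.

For a partial matching $\omega'$, let $\mathcal D(\omega')$ be the sum of $\varphi$ over uncovered white vertices minus the sum over uncovered black vertices. Fix a square $\Sigma\subset\D(0,\delta_1)$. Consider all partial matchings of $\Omega_n$ whose uncovered vertices lie within distance $10$ of $\partial(n\Sigma)$. There are $e^{O(n)}$ possible uncovered sets, each of size $O(n)$. By Lemma~\ref{lem:switch}(b) and \eqref{eq:Mgauge},
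\begin{equation}\label{eq:defects}
\sum_{\omega'}\mathrm{wt}(\omega')e^{-\mathcal D(\omega')}\le Ze^{o(n^2)} .
\end{equation}

We now bound this sum from below. Call a perfect matching \textit{good} if its height function is within $\delta n$ of $nh(\cdot/n)$ on $n\Sigma$. For $\delta\to0$ slowly, good matchings have total weight at least $Z/2$. From a good $\omega$ delete every edge within distance $2$ of $n\Sigma$. The weights of the deleted edges multiply to $e^{O(n^{3/2})}$. So by \eqref{eq:CKP} the distinct partial matchings obtained in this way have total weight at least
\[
Z\exp\Big(-n^2\int_\Sigma\ent(\nabla h)-o(n^2)\Big).
\]
To each of them add any pattern close to $h'(x)=h(x)+t\cdot x$, where $t\in\R^2$ is small. This produces distinct terms $\omega'$ of \eqref{eq:defects}. Since $\mathcal D(\omega)=0$,
\[
\mathcal D(\omega')=\sum_e(1_{e\in\omega'}-1_{e\in\omega})\big(\varphi(b_e)-\varphi(w_e)\big)
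=n^2\int_\Sigma(t_2\,\partial_1\gamma-t_1\,\partial_2\gamma)+o(n^2).
\]
Indeed, $1_{\omega'}-1_\omega$, viewed as a flow from white to black, is the dual gradient of the height difference. It is bounded and converges weakly on $\Sigma$ to $(t_2,-t_1)$. The discrete gradient of $\varphi$ converges to $\nabla\gamma$ in $L^1$.

Now \eqref{eq:CKP} and \eqref{eq:defects} give
\[
\int_\Sigma\big(\ent(\nabla h+t)-\ent(\nabla h)\big)\le\int_\Sigma(t_2\,\partial_1\gamma-t_1\,\partial_2\gamma).
\]
This holds for all small $t$ and all squares $\Sigma$. Therefore
\[
\partial_1\gamma=(\partial_2\ent)(\nabla h),\qquad \partial_2\gamma=-(\partial_1\ent)(\nabla h).
\]
Thus $\gamma$ is $C^2$ and does not depend on the subsequence. By \eqref{eq:ent}, $\nabla\gamma=\pi(-\partial_2h,\partial_1h)+o(|z|)$. The symmetry of $D^2\gamma(0)$ gives $\Delta h(0)=0$, and \eqref{eq:Lambda} gives $\gamma(z)=\frac12\Re(\Lambda z^2)+o(|z|^2)$.\qed

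\section{A polynomial bound on the inverse Kasteleyn matrix}\label{sec:poly}

For admissible $Q$ with center $x_*$, let
\[
\Theta(Q,r)=\max_{w,b\in\D(x_*,r)}\big(\log|F(w,b)|-Q(w)+Q(b)\big).
\]

\subsection{Improvement of flatness}

\begin{lemma}\label{lem:flat}
Fix $\alpha\in(0,1)$. There are $\theta\in(0,1/4)$ and $\delta,C>0$ such that the following holds for large $n$. Let $Q$ be admissible, with $|n\lambda-\Lambda|\le|\Lambda|/4$ and $|x_*|\le\delta_0n/2$. Suppose that
\[
\delta^{-1}\max(\log n,\,r^4/n^3)\le E\le\delta r^2/n,\qquad \Theta(Q,r)\le E .
\]
Then there is an admissible $Q'$ with
\[
|\lambda'-\lambda|\le CE/r^2,\qquad |x_*'-x_*|\le CnE/r,\qquad \Theta(Q',\theta r)\le\theta^{2+\alpha}E .
\]
\end{lemma}

\begin{proof}
The constants $\theta$ and $C$ are chosen in Step 5. If no $\delta$ works, there is a sequence of counterexamples with $n\to\infty$ and
\[
\log n=o(E),\qquad r^4/n^3=o(E),\qquad E=o(r^2/n).
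\]
In particular $\sqrt n\ll r\ll n$. We measure positions from $x_*$.

For a fixed harmonic polynomial $H$ of degree at most $2$, put $Q_H=Q+EH(\cdot/r)$. Up to an additive constant, $Q_H$ is admissible with center $o(r)$. Its increments along edges of $\D(0,r)$ are $o(1)$. By Theorem~\ref{thm:P}(a),
\begin{equation}\label{eq:PH}
|P_{Q_H}(w,b)|\le\exp\big(Q_H(w)-Q_H(b)+o(E)\big)\quad\text{on }\D(0,r).
\end{equation}

Let $b_n/r\to y$ and $w_n/r\to y^*$, where $y,y^*$ are nonzero points of the open unit disc. Put
\[
U_n(w)=\frac{\log|F(w,b_n)|-Q(w)+Q(b_n)}E,\qquad
U^*_n(b)=\frac{\log|F(w_n,b)|-Q(w_n)+Q(b)}E .
\]
Both are at most $1$. After passing to a subsequence, their hypographs converge. This means that there is an upper semicontinuous $U$ on the unit disc, with values in $[-\infty,1]$, such that $\limsup U_n(x)\le U(z)$ whenever $x/r\to z$, and $U_n(x)\to U(z)$ for some such sequence. Define $U^*$ likewise. Steps 1 and 2 are written for $U$, and they apply to $U^*$ by transposition.

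\medskip\noindent\textit{Step 1: a maximum principle.}
Call two white vertices \textit{linked} if they have a common neighbor. Let $S$ be a set of white vertices, none adjacent to $b_n$, whose rescaled positions lie in a compact subset of the open unit disc. Let $\partial S$ be the set of vertices outside $S$ that are linked to $S$. With $f=F(\cdot,b_n)$ we have $f1_S=P_{Q_H}K(f1_S)$. At a black vertex adjacent to $S$ we have $K(f1_S)=-K(f1_{\partial S})$, and at other black vertices $K(f1_S)=0$. Polynomial factors are $e^{o(E)}$, so \eqref{eq:PH} gives
\begin{equation}\label{eq:MP}
\max_S\big(U_n-H(\cdot/r)\big)\le\max_{\partial S}\big(U_n-H(\cdot/r)\big)+o(1),
\end{equation}
uniformly in $S$. Hence $U-H$ has no strict local maximum away from $y$. If a $C^2$ function with negative Laplacian touched $U$ from above, the harmonic part of its Taylor polynomial would produce such a maximum. So away from $y$, the function $U$ is subharmonic or identically $-\infty$.

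\medskip\noindent\textit{Step 2: the pole.}
Take $q$ from Theorem~\ref{thm:P}(c) with $b_0=b_n$. Let $S$ be the set of white vertices in $r\D(y,t)$, with $t$ small. In the identity $\sum_bq(b)K(f1_S)(b)=0$, the vertex $b_n$ contributes $1$. All other nonzero terms come from the boundary of the disc. The bound on $q$ then gives $\max_{\partial\D(y,t)}U\ge0$. Redefine $U(y)=\limsup_{z\to y,\,z\neq y}U(z)$. Since $U$ is bounded above, it is now subharmonic on the whole disc, and
\begin{equation}\label{eq:pole}
U(y)\ge0,\qquad U^*(y^*)\ge0 .
\end{equation}

\medskip\noindent\textit{Step 3: crossing paths.}
Passing to a subsequence, let $\mathfrak m\in[-\infty,\infty]$ be the limit of
\[
\mathfrak m_n=\big(\log M(w_n,b_n)-Q(w_n)+Q(b_n)\big)/E .
\]
We claim that
\begin{equation}\label{eq:product}
U+U^*\le\mathfrak m .
\end{equation}
By Lemma~\ref{lem:switch}(a), $U_n(w)+U_n^*(b)\le\mathfrak m_n+o(1)$ for every edge $(w,b)$. This does not suffice by itself, since $U_n$ and $U_n^*$ could be large at different nearby points. We use planarity to find an edge on which both are large.

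Let $z\neq y,y^*$ be a point where $U$ and $U^*$ are finite, and let $\eta>0$. Choose a small closed disc $\mathcal O$, with center $z$ and radius $t$, that avoids $y,y^*$ and on which $U<U(z)+\eta$ and $U^*<U^*(z)+\eta$. For an angle $\vartheta$ let
\[
H(z+t\xi)=-12\eta\Re\big(2e^{-i\vartheta}\xi+e^{-2i\vartheta}\xi^2\big).
\]
Then $H(z)=0$ and $|H|\le36\eta$ on $\mathcal O$. On $\partial\mathcal O$ we have $H\ge4\eta$ outside the arc $|\arg\xi-\vartheta|<75^\circ$.

Choose white vertices $x$ with $x/r\to z$ and $U_n(x)\to U(z)$. Let $S$ be the linked component of $x$ in
\[
\{w\in r\mathcal O:\ U_n(w)-H(w/r)\ge U(z)-\eta\}.
\]
By \eqref{eq:MP}, some vertex of $\partial S$ satisfies the same inequality, so it lies outside $r\mathcal O$. Thus there is a lattice path from $x$ to the circle $r\partial\mathcal O$, stopped when it first meets the circle, whose white vertices all lie in $S$. On these vertices $U_n\ge U(z)-37\eta$. At the endpoint $H\le2\eta+o(1)$, so the endpoint lies on the arc $|\arg\xi-\vartheta|<75^\circ$.

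Let $\vartheta$ run over the multiples of $10^\circ$. The union of these paths is a connected subset of $r\mathcal O$ that meets every closed boundary arc of length $160^\circ$. In the same way we obtain such a set for $U^*_n$, on whose black vertices $U^*_n\ge U^*(z)-37\eta$.

The two sets intersect. Otherwise all boundary points of the second would lie in a single arc between boundary points of the first. That arc has length at most $160^\circ$, so the second set would miss an arc of length $200^\circ$. Hence the sets share a vertex. It follows that some white vertex of the first is adjacent to some black vertex of the second, and so $U(z)+U^*(z)-74\eta\le\mathfrak m$. This proves \eqref{eq:product} away from $y,y^*$. The sub-mean value inequality extends it to those two points.

\medskip\noindent\textit{Step 4: the limit is harmonic.}
First take $w_n$ adjacent to $b_n$, so that $y^*=y$ and $\mathfrak m\le0$. By \eqref{eq:pole} and \eqref{eq:product}, the subharmonic function $U+U^*$ attains its maximum $0$ at $y$. So it vanishes identically. Hence $U=-U^*$ is harmonic, $|U|\le1$ and $U(y)=0$.

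Fix one such sequence of edges $(w_n^0,b_n^0)$ and a subsequence, and call the resulting harmonic function $Y$. Let $(w_n,b_n)$ be any other such sequence, with limit $U$ along a further subsequence. Apply \eqref{eq:product} to the pairs $(w_n^0,b_n)$ and $(w_n,b_n^0)$. We get
\[
U-Y\le\mathfrak m',\qquad Y-U\le\mathfrak m'' .
\]
Lemma~\ref{lem:switch}(a) gives $M(w_n,b_n^0)M(w_n^0,b_n)\le a^{-2}$, and so $\mathfrak m'+\mathfrak m''\le0$. Therefore $U-Y$ is constant, that is, $U=Y-Y(y)$. We conclude that
\begin{equation}\label{eq:cocycle}
\limsup\frac{\log|F(w,b)|-Q(w)+Q(b)}E\le Y(z)-Y(y)
\end{equation}
whenever $w/r\to z$ and $b/r\to y$ in the open unit disc, with $y\ne0$ and $z\neq y$.

\medskip\noindent\textit{Step 5: the new quadratic.}
Let $H$ be the second order Taylor polynomial of $Y$ at $0$. Since $Y$ is harmonic and $|Y|\le1$, the coefficients of $H$ are bounded by an absolute constant, and $|Y-H|\le C_0|z|^3$ for $|z|\le3/4$. Let $Q'$ be $Q_H$ minus its critical value. Then the bounds on $\lambda'-\lambda$ and $x_*'-x_*$ hold.

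Apply \eqref{eq:reproduce} to $F-P_{Q'}$, with $\chi$ and $\chi'$ the indicators of $\D(0,2\theta r)$ and $\D(0,3\theta r)$. The right side involves only pairs $(w,b)$ next to the two boundary circles, and \eqref{eq:cocycle} applies to these. Together with \eqref{eq:PH}, this gives
\[
\Theta(Q',\theta r)\le\big(35C_0\theta^3+o(1)\big)E .
\]
Choose $\theta$ so that $35C_0\theta^3<\theta^{2+\alpha}$. Then our counterexamples satisfy the conclusion of the lemma, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poly}}

Choose $\alpha<1$ with $(1+\alpha)/(2+\alpha)>\beta'$. Let $Q^0(x)=\Re(\Lambda x^2)/(2n)$. By Theorem~\ref{thm:macro} and a diagonal argument, there are sequences $1/\log n\le\sigma_n\le\eta_n\to0$ such that $\Theta(Q^0,\sigma_nn)\le\eta_n\sigma_n^2n$. Put
\[
r_j=\theta^j\sigma_nn,\qquad E_j=\theta^{(2+\alpha)j}\eta_n\sigma_n^2n .
\]
For every $j$ we have $E_jn/r_j^2\le\eta_n$ and $E_jn^3/r_j^4\ge1/\sigma_n$. So we can apply Lemma~\ref{lem:flat} repeatedly as long as $E_j\ge\delta^{-1}\log n$. We obtain quadratics $Q^j$ with $\Theta(Q^j,r_j)\le E_j$. The changes in $\lambda$ and $x_*$ form geometric series, with sums $O(\eta_n/n)$ and $O(\eta_n\sigma_nn)$. Thus the hypotheses on $\lambda$ and $x_*$ persist.

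At the first $j$ with $E_j<\delta^{-1}\log n$ we still have $E_j\ge1$. Hence $\theta^{(2+\alpha)j}\ge1/n$, and $r_j\ge\sigma_nn^{(1+\alpha)/(2+\alpha)}\ge n^{\beta'}$. Take $Q_n=Q^j$.\qed

\section{A sharp bound on the remainder}\label{sec:sharp}

Write $Q=Q_n$, $P=P_Q$ and $R=F-P$, and measure positions from $x_n$. Fix $\beta_1\in(\beta,\beta')$ and put
\[
N(r)=r\max_{w,b\in\D(0,r)}|R(w,b)|\,e^{-Q(w)+Q(b)} .
\]
Note that $r^4/n^3\to0$ for $r\le n^{\beta'}$.

\subsection{Decay from positivity of the variance}

\begin{lemma}\label{lem:decay}
Fix $J>1$. For large $n$ and all $n^{\beta_1}\le r\le n^{\beta'}/8$,
\[
N(r)\le\max\big(\log n,\ N(8r)/J\big).
\]
\end{lemma}

\begin{proof}
Suppose that, along a sequence, $N:=N(r)>\log n$ and $N(8r)<JN$. Then
\begin{equation}\label{eq:Rbound}
|R(w,b)|\le JNr^{-1}e^{Q(w)-Q(b)}\quad\text{on }\D(0,8r).
\end{equation}

We first pass to a real gauge. Let $\iota(x)=1$ if $x_2$ is even and $\iota(x)=i$ otherwise. For the rest of this proof, multiply the $(x,x')$ entry of each of $K,F,P,R$ by $\overline{\iota(x)}\,\iota(x')$. Then $K$ and $F$ are real, and \eqref{eq:det} and \eqref{eq:reproduce} are unchanged. Let $\nn(x)$ be the unit complex number $\overline{\iota(x)}\,e^{i\Im G(x)}$, viewed as a column vector in $\R^2$. With $z=w/r$ and $\zeta=b/r$, Theorem~\ref{thm:P}(b) becomes
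\begin{equation}\label{eq:Preal}
re^{-Q(w)+Q(b)}P(w,b)=\nn(w)^{T}\mathbf C(z,\zeta)\,\nn(b)+o(1).
\end{equation}
Here $\mathbf C$ is a real $2\times2$ matrix, real analytic where $z,\zeta,z-\zeta\neq0$.

Around any face, the two white vertices have different values of $\iota$, and $G$ varies by $o(1)$. So their vectors $\nn$ form an asymptotically orthonormal basis. The same holds for the two black vertices.

\medskip\noindent\textit{Step 1: a limit of the remainder.}
Apply \eqref{eq:reproduce} with $\chi=\chi'$ a smooth cutoff on scale $r$, equal to $1$ on $\D(0,5r)$ and supported in $\D(0,6r)$. The commutators have entries $O(1/r)$, supported on an annulus. By \eqref{eq:Rbound} and \eqref{eq:Preal}, along a subsequence,
\begin{equation}\label{eq:T}
\frac rN\,e^{-Q(w)+Q(b)}R(w,b)=\nn(w)^T\TT(z,\zeta)\,\nn(b)+o(1),
\end{equation}
locally uniformly for $z,\zeta$ in the punctured disc $\mathcal O=\{0<|z|<4\}$. Here
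\[
\TT(z,\zeta)=\iint\mathbf C(z,z')\,d\nu(z',\zeta')\,\mathbf C(\zeta',\zeta),
\]
and $\nu$ is a weak limit of matrix valued measures of bounded total variation, supported on $\{5\le|z'|,|\zeta'|\le6\}$. So $\TT$ is real analytic on $\mathcal O\times\mathcal O$. It is real, because $F$ is real and $P$ is negligible in \eqref{eq:T} off the diagonal.

Moreover $\TT\not\equiv0$. To see this, use \eqref{eq:reproduce} with a cutoff between radii $2r$ and $3r$, together with Theorem~\ref{thm:P}(a). It bounds $N$ by $Cr$ times the maximum of $|R|e^{-Q(w)+Q(b)}$ over pairs in that annulus. If $\TT$ vanished, this would give $N=o(N)$.

\medskip\noindent\textit{Step 2: a variance.}
Let $\Phi$ be a continuous, compactly supported function from $\mathcal O$ to real $2\times2$ matrices. Consider the faces whose lower left corner lies in $2\Z^2$; no two of them share an edge. The four edges of such a face $f$ realize all four pairs of a white and a black vertex of $f$. So there are bounded real numbers $\varphi_e$ with
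\[
\sum_{e\in\partial f}\varphi_eK_e\,e^{Q(w_e)-Q(b_e)}\,\nn(b_e)\,\nn(w_e)^T=\Phi(f/r).
\]
Set $\varphi_e=0$ on all other edges. By \eqref{eq:det},
\[
0\le\operatorname{Var}\sum_e\varphi_e1_{e\in\omega}
=\sum_e\varphi_e^2\,\mathbb P(e\in\omega)-\sum_{e,e'}\varphi_e\varphi_{e'}K_eK_{e'}F(w_e,b_{e'})F(w_{e'},b_e).
\]
The first sum is $O(r^2)$. In the second, substitute $F=P+R$. The gauge factors cancel up to a bounded factor. By Theorem~\ref{thm:P}(a) and \eqref{eq:Rbound}, the terms with two factors $P$ contribute $O(r^2\log r)$, and the mixed terms contribute $O(r^2N)$. All of these are $o(r^2N^2)$, since $N>\log n$. By \eqref{eq:T}, the terms with two factors $R$ sum to $\frac1{16}r^2N^2(I(\Phi)+o(1))$, where
\[
I(\Phi)=\iint\tr\big(\Phi(z)\TT(z,\zeta)\Phi(\zeta)\TT(\zeta,z)\big)\,d^2z\,d^2\zeta .
\]
Hence $I(\Phi)\le0$ for every $\Phi$.

\medskip\noindent\textit{Step 3: the contradiction.}
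Let $\Phi$ approach the point mass $\TT(z,z)^T\delta_z$. We get $\tr\big((\TT(z,z)^T\TT(z,z))^2\big)\le0$, so $\TT$ vanishes on the diagonal. Next let $\Phi$ approach $\Phi_1\delta_z+\Phi_2\delta_\zeta$. Then
\[
\tr\big(\Phi_1\TT(z,\zeta)\Phi_2\TT(\zeta,z)\big)\le0\quad\text{for all }\Phi_1,\Phi_2 .
\]
The left side is bilinear in $(\Phi_1,\Phi_2)$, so it vanishes. Therefore $\TT(z,\zeta)=0$ or $\TT(\zeta,z)=0$. The product of the real analytic functions $\|\TT(z,\zeta)\|^2$ and $\|\TT(\zeta,z)\|^2$ thus vanishes on the connected set $\mathcal O\times\mathcal O$. Hence $\TT\equiv0$, contradicting Step 1.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

By Theorems~\ref{thm:poly} and \ref{thm:P}(a), $N(n^{\beta'})\le n^C$. Apply Lemma~\ref{lem:decay} at the radii $8^{-j}n^{\beta'}$ that are at least $n^{\beta_1}$. There are $(\beta'-\beta_1)\log_8n+O(1)$ of them. If $J$ is large enough, the smallest of these radii satisfies $N(r)\le\log n$. Hence $|R(w,b)|\le n^{-\beta_1}(\log n)\,e^{Q(w)-Q(b)}$ on $\D(0,n^{\beta_1})$, which implies the theorem.\qed

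\appendix
\section{Asymptotics of the local inverse}\label{sec:appendix}

Here we prove Theorem~\ref{thm:P}.

\subsection{Asymptotic coordinates}

Replace $u,v$ by $2\sqrt\lambda\,u,\,2\sqrt\lambda\,v$. In this appendix put
\[
z=\sqrt\lambda\,(w-x_*),\qquad \zeta=\sqrt\lambda\,(b-x_*),\qquad m=\frac{\mu}{2\sqrt{|\lambda|}},\qquad \varrho=\frac{c_0}{2\sqrt{|\lambda|}} .
\]
The number $m$ is bounded above and below, and $Q(w)=\Re z^2/2$. The annulus becomes $\{m^2/\varrho\le|u|\le\varrho\}$, with $\Gamma$ on the real axis and $\Gamma'$ on the imaginary axis. Also $|z|,|\zeta|\le Cc_*\varrho$. By \eqref{eq:ks},
\begin{equation}\label{eq:exponent}
k\cdot(w-x_*)-V=\Big(uz-\frac{u^2}2\Big)+\Big(\frac{m^2\bar z}u-\frac{m^4}{2u^2}\Big)
+O\big(r|\lambda|^{3/2}\max(|u|,m^2/|u|)^3\big).
\end{equation}
The reflection $\sigma u=m^2/\bar u$ preserves arguments, and it conjugates the left side of \eqref{eq:exponent}. The factors $1+\eps\tau_\pm/u$ of the plane waves become $1+O(1/|u|)$. The factors $\cosh k_j$ stay close to $1$.

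\subsection{Contours of integration}

Fix a constant $t_0\ge1+2m$. Let $\xi=\xi_1+i\xi_2$, where $\xi_1$ has the sign of $\Re\zeta$, $\xi_2$ has the sign of $\Im z$, and
\[
|\xi_1|=\max(|\Re\zeta|,t_0),\qquad |\xi_2|=\max(|\Im z|,t_0).
\]
Let $L$ run from $-\varrho$ to $\varrho$ along the chord $\Im u=\xi_2$, joined to its endpoints by short arcs of $|u|=\varrho$. Let $L'$ run from $-i\varrho$ to $i\varrho$ along the chord $\Re v=\xi_1$ in the same way.

Deform $\Gamma$ to $L-\sigma L$, and then $\Gamma'$ to $L'-\sigma L'$. The first deformation picks up the residue at $u=v$ along the imaginary axis, from $\sigma(i\xi_2)$ to $i\xi_2$. The second picks it up along $\sigma L$ from $\sigma\xi$ to $\sigma(i\xi_2)$, and along $L$ from $i\xi_2$ to $\xi$. Together the residues give the integrand of \eqref{eq:ray}, integrated from $\sigma\xi$ to $\xi$ inside one closed quadrant.

Let $\ell'$ be the straight path from the outer endpoint of $\ell$ to $\xi$, with a detour along $|u|=t_0$ if it meets the disc $|u|<t_0$. The path $\ell$ is homotopic in the annulus to $\ell'$, followed by the radial segment from $\xi$ to $\sigma\xi$, followed by $\sigma\ell'$ reversed. The radial segment cancels the residue term. Thus $P_Q(w,b)$ is the sum of three terms:
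\begin{enumerate}
\item[(i)] the double integral in \eqref{eq:P}, taken over $(L-\sigma L)\times(L'-\sigma L')$;
\item[(ii)] the single integral in \eqref{eq:ray}, taken over $\ell'-\sigma\ell'$;
\item[(iii)] an error $O(e^{-c|w-b|})$.
\end{enumerate}

\subsection{Proof of part (a)}

For small $c_*$ the Lipschitz constant of $Q$ on $\D(x_*,r)$ is small. So term (iii) is at most $Ce^{Q(w)-Q(b)-c|w-b|/2}$.

\medskip\noindent\textit{The double integral.}
On the chord of $L$ we have $|\Im(u-z)|\le t_0$, and on its arcs $|\Im(u-z)|\le|u-z|/10$. Hence on $L$,
\[
\Re(uz-u^2/2)\le Q(w)-|u-z|^2/3+C .
\]
Since $|u|\ge t_0$, the second bracket in \eqref{eq:exponent} is $O(1+|u-z|)$. The error term in \eqref{eq:exponent} is at most
\[
Cr|\lambda|^{3/2}\big(|z|^3+\varrho|u-z|^2\big)\le Cr^4/n^3+Cc_*|u-z|^2 .
\]
So for small $c_*$ and $u\in L$, both at $u$ and at $\sigma u$,
\begin{equation}\label{eq:gauss}
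\big|e^{k\cdot(w-x_*)-V}\big|\le C\exp\big(Q(w)+Cr^4/n^3-|u-z|^2/4\big).
\end{equation}
In the same way, for $v\in L'$, both at $v$ and at $\sigma v$,
\begin{equation}\label{eq:gauss2}
\big|e^{-k\cdot(b-x_*)+V}\big|\le C\exp\big(-Q(b)+Cr^4/n^3-|v-\zeta|^2/4\big).
\end{equation}

Parametrize $\sigma L$ by $u\in L$. The plane wave factor times the line element is then $O(|du|/|u|)$, and similarly on $\sigma L'$. Also
\[
|\sigma u-\sigma v|=\frac{m^2|u-v|}{|uv|},\qquad |u-\sigma v|\ge\frac{|u|}2,\qquad |\sigma u-v|\ge\frac{|v|}2 .
\]
Therefore the non-exponential part of the integrand is $O(\sqrt{|\lambda|}/|u-v|)$ on $L\times L'$ and on $\sigma L\times\sigma L'$. It is $O(\sqrt{|\lambda|}/|uv|)$ on the two mixed products. The chords cross at a right angle, so the singularity is integrable. Integrating against the Gaussians in \eqref{eq:gauss} and \eqref{eq:gauss2} gives the factors
\begin{equation}\label{eq:factors}
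\frac{C\sqrt{|\lambda|}}{1+|z-\zeta|}\qquad\text{and}\qquad\frac{C\sqrt{|\lambda|}}{(1+|z|)(1+|\zeta|)}
\end{equation}
respectively. Both are at most $C/|w-b|$.

\medskip\noindent\textit{The single integral.}
Put $d=z-\zeta$. Since $|\xi|$ is a small fraction of $\varrho$, the path $\ell'$ is nearly parallel to $\ell$. So on $\ell'$,
\[
\Re(ud)\le\Re(\xi d)-|u-\xi||d|/2+C|d| ,
\]
where the last term accounts for the detour. The term $m^2\bar d/u$ is $O(|d|)$. By \eqref{eq:ks} and the smallness of $c_0$, replacing $s$ by $k$ changes the exponent by at most $Cr^4/n^3+|u-\xi||d|/4$. Finally $\xi=\Re\zeta+i\Im z+O(1)$, which gives
\[
\Re(\xi d)\le Q(w)-Q(b)-|d|^2/2+C|d| .
\]
On $\sigma\ell'$ the exponent has the same real part, and the two plane wave factors are offset by the Jacobian of $\sigma$. Hence term (ii) is at most
\begin{equation}\label{eq:single}
C|w-b|^{-1}\exp\big(Q(w)-Q(b)+Cr^4/n^3-|d|^2/4\big).
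\end{equation}
This proves (a).

\subsection{Proof of parts (b) and (c)}

In (b), the quantities $|z|$, $|\zeta|$ and $|d|$ are all of order $r/\sqrt n\to\infty$. Terms (ii) and (iii) and the mixed products are negligible, by \eqref{eq:factors} and \eqref{eq:single}.

On $L\times L'$, the bounds \eqref{eq:gauss} and \eqref{eq:gauss2} allow us to restrict to bounded $u-z$ and $v-\zeta$. There the error in \eqref{eq:exponent} tends to $0$. The second bracket is $m^2\bar z/z+o(1)$, the plane wave factors tend to $1$, and $u-v=d(1+o(1))$. The two Gaussian integrals equal $\sqrt{2\pi}$ and $i\sqrt{2\pi}$. So this product contributes
\[
\frac{2\sqrt\lambda\,\kappa}{z-\zeta}\,e^{z^2/2-\zeta^2/2}\,e^{m^2\bar z/z-m^2\bar\zeta/\zeta}\,(1+o(1))
=r^{-1}e^{Q(w)-Q(b)}\big(X+o(1)\big).
\]
Here we used $\kappa\to1/(4\pi)$ and $\mu^2/(4\lambda)\to B^2/(8\Lambda)$.

On $\sigma L\times\sigma L'$ the exponent is conjugated. In the original variables, the product of the plane wave factors is $\eps(w)\eps(b)\mu^2/(uv)$ up to a factor $1+o(1)$. The reflection $(u,v)\mapsto(\mu^2/\bar u,\mu^2/\bar v)$ turns
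\[
\frac{\mu^2}{uv}\,\frac{du\,dv}{2\pi i\,(u-v)}\qquad\text{into the complex conjugate of}\qquad\frac{du\,dv}{2\pi i\,(u-v)} .
\]
So this product contributes the term $\eps(w)\eps(b)\bar X$. This proves (b).

For (c), work in the original variables and put
\[
q_0(b)=\int_{\Gamma'}\phi^*_v(b)\exp\big(k(v)\cdot b_0-s(v)\cdot(b_0-x_*)+V(v)\big)\,dv .
\]
Then $q_0K=0$. The exponent differs from $-s\cdot(b-x_*)+V$ by $(s-k)\cdot(b-b_0)$, which obeys the same bound as the error in \eqref{eq:exponent}. Deforming $\Gamma'$ to $L'-\sigma L'$ and using \eqref{eq:gauss2}, we get
\[
|q_0(b)|\le C\sqrt{|\lambda|}\,e^{-Q(b)+Cr^4/n^3}.
\]
At $b=b_0$ the error term vanishes identically, and $|\zeta|\to\infty$. The Gaussian integral over $L'$ then has modulus at least $c\sqrt{|\lambda|}\,e^{-Q(b_0)}$, while the integral over $\sigma L'$ is smaller by a factor $O(1/|\zeta|)$. So $q=q_0/q_0(b_0)$ has the required properties. For white vertices use $\phi_u$ and $\Gamma$ instead.\qed

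\begin{thebibliography}{99}\small
\bibitem{Agg} A. Aggarwal. Universality for lozenge tiling local statistics. \textit{Ann. of Math.} 198 (2023).
\bibitem{Bain} E. Bain. Local correlation functions of the two-periodic weighted Aztec diamond in mesoscopic limit. arXiv:2204.06378.
\bibitem{Bain2} E. Bain. A numerical study of two-point correlation functions of the two-periodic weighted Aztec diamond in mesoscopic limit. arXiv:2304.09393.
\bibitem{BP} G. Barles and B. Perthame. Discontinuous solutions of deterministic optimal stopping time problems. \textit{RAIRO Mod\'el. Math. Anal. Num\'er.} 21 (1987).
\bibitem{BCJ} V. Beffara, S. Chhita and K. Johansson. Airy point process at the liquid-gas boundary. \textit{Ann. Probab.} 46 (2018).
\bibitem{BR} P. Belov and N. Reshetikhin. The two-point correlation function in the six-vertex model. \textit{J. Phys. A} 55 (2022).
\bibitem{BHS} N. Berestycki and L. Haunschmid-Sibitz. Near-critical dimers and massive SLE. arXiv:2203.15717.
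\bibitem{BMR} N. Berestycki, S. Mason and L. Rey. Massive holomorphicity of near-critical dimers and sine-Gordon model. arXiv:2603.06498.
\bibitem{BBG} T. Berggren, A. Borodin and T. George. Dimer models on astroidal zig-zag graphs. arXiv:2605.03896.
\bibitem{Chh} S. Chhita. The height fluctuations of an off-critical dimer model on the square grid. \textit{J. Stat. Phys.} 148 (2012).
\bibitem{CDF} S. Chhita, D. Dauvergne and T. Finn. The Airy line ensemble at the rough-smooth boundary. arXiv:2602.24063.
\bibitem{CJ} S. Chhita and K. Johansson. Domino statistics of the two-periodic Aztec diamond. \textit{Adv. Math.} 294 (2016).
\bibitem{CY} S. Chhita and B. Young. Coupling functions for domino tilings of Aztec diamonds. \textit{Adv. Math.} 259 (2014).
\bibitem{CEP} H. Cohn, N. Elkies and J. Propp. Local statistics for random domino tilings of the Aztec diamond. \textit{Duke Math. J.} 85 (1996).
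\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp. A variational principle for domino tilings. \textit{J. Amer. Math. Soc.} 14 (2001).
\bibitem{DS} D. De Silva and O. Savin. Minimizers of convex functionals arising in random surfaces. \textit{Duke Math. J.} 151 (2010).
\bibitem{DK} M. Duits and A. Kuijlaars. The two-periodic Aztec diamond and matrix valued orthogonal polynomials. \textit{J. Eur. Math. Soc.} 23 (2021).
\bibitem{GCI} Geometric correlation inequalities for the quantum XY and dimer models. arXiv:2612.37706.
\bibitem{HL} O. Heilmann and E. Lieb. Theory of monomer-dimer systems. \textit{Comm. Math. Phys.} 25 (1972).
\bibitem{Hua} J. Huang. Height fluctuation for lozenge tilings of polygons. arXiv:2609.04789.
\bibitem{Kas} P. Kasteleyn. The statistics of dimers on a lattice. \textit{Physica} 27 (1961).
\bibitem{Ken97} R. Kenyon. Local statistics of lattice dimers. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997).
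\bibitem{Ken01} R. Kenyon. Dominos and the Gaussian free field. \textit{Ann. Probab.} 29 (2001).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield. Dimers and amoebae. \textit{Ann. of Math.} 163 (2006).
\bibitem{Mas} S. Mason. Two-periodic weighted dominos and the sine-Gordon field at the free fermion point: I. arXiv:2209.11111.
\bibitem{Sav} O. Savin. Small perturbation solutions for elliptic equations. \textit{Comm. Partial Differential Equations} 32 (2007).
\bibitem{Sos} A. Soshnikov. Gaussian limit for determinantal random point fields. \textit{Ann. Probab.} 30 (2002).
\end{thebibliography}

\end{document}
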